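\documentclass[12pt,a4paper]{amsart}

\title{Descents and Element Centralizers in Coxeter Groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\let\emptyset\varnothing

\newcommand{\Size}[1]{\left|#1\right|}
\newcommand{\Span}[1]{\left<#1\right>}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Wt}{\widetilde{W}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

\renewcommand{\labelenumi}{(\roman{enumi})}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

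\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
  By a theorem of Gessel and Reutenauer, the number of permutations
  with given cycle type and descent set is the scalar product of a
  descent character and a character induced from a linear character of
  a centralizer.  We prove this for every conjugacy class of every
  finite Coxeter group.  The linear character comes from one
  construction, which also applies to twisted classes and to infinite
  Coxeter groups.  It decides whether an element is conjugate, under a
  standard parabolic subgroup, to a minimal length coset
  representative.  As applications we obtain character formulas for
  the modules defined by Solomon's descent algebra and for the
  cohomology of the reflection arrangement, and we answer a question
  of Fulman on card shuffling and semisimple orbits.
\end{abstract}

\maketitle

\section{Introduction}
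\label{sec:intro}

Let $(W,S)$ be a Coxeter system with $S$ finite, and let $\ell$ be its
length function.  An element $x \in W$ has a conjugacy class and a
descent set $\DD(x) = \{s \in S : \ell(sx) < \ell(x)\}$.  To know how
these two invariants are distributed jointly is to know how each class
meets the sets
\[
  X_J = \{x : \DD(x) \cap J = \emptyset\}, \qquad J \subseteq S,
\]
of minimal length coset representatives of the standard parabolic
subgroups~$W_J$.  For finite $W$, let $\pi_J = \Ind_{W_J}^W 1$.
Solomon~\cite{Solomon1968} showed that
\[
  \sigma_D = \sum_{I \subseteq D} (-1)^{\Size{D \setminus I}}\, \pi_{S \setminus I}
\]
is a character of $W$ for each $D \subseteq S$.  These are the
\emph{descent characters}, and Solomon's character formula says that
$\sigma_S$ is the sign character.

For the symmetric group, Gessel and Reutenauer~\cite{GR} proved that
the number of conjugates of $w$ with descent set $D$ is the scalar
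product of $\sigma_D$ with a higher Lie character, which is induced
from a linear character of the centralizer $C_W(w)$.  Analogues in
type $B$ are due to Reiner~\cite{Reiner} and Poirier~\cite{Poirier};
see also~\cite{AAER, AHR}.  They rest on the combinatorics of
necklaces.  For an arbitrary finite Coxeter group, Blessenohl, Hohlweg
and Schocker~\cite{BHS} obtained a coarser result, in which a
conjugacy class is replaced by the set of all elements whose parabolic
closure is conjugate to a given $W_J$.  It does not separate the
cuspidal classes, those which meet no proper parabolic subgroup, and
it does not involve centralizers.

The cuspidal classes also mark the limit of the description of
centralizers by Konvalinka, Pfeiffer and R\"over~\cite{KPR}.  They
show, for finite $W$, that $C_W(w)/C_P(w) \cong N_W(P)/P$, where $P$
is the smallest parabolic subgroup containing $w$, and they determine
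when this extension splits.  That leaves the centralizer of the
cuspidal element $w$ of $P$.  Here we study $C_W(w)$ by means of the
smallest nontrivial parabolic subgroups that are \emph{normalized} by
$w$.  They meet $C_W(w)$ in cyclic groups which behave much like the
rank one subgroups of a complex reflection group.  This leads to a
Gessel--Reutenauer theorem for all Coxeter groups.

\begin{Theorem} \label{thm:main}
  Let $(W,S)$ be a Coxeter system with $S$ finite.  There are linear
  characters $\varphi_w \colon C_W(w) \to \C^{\times}$, one for each
  $w \in W$, with $\varphi_{xwx^{-1}}(xzx^{-1}) = \varphi_w(z)$ for
  all $x \in W$, which have the following properties.
  \begin{enumerate}
  \item Let $J \subseteq S$.  Then $w$ is conjugate under $W_J$ to an
    element of $X_J$ if and only if $\varphi_w$ is trivial on
    $C_{W_J}(w)$.  This element of $X_J$ is then unique.
  \item If $W$ is finite and $C$ is the conjugacy class of $w$, then
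    \[
      \Size{\{x \in C : \DD(x) = D\}}
      = \bigl\langle \Ind_{C_W(w)}^W \varphi_w,\, \sigma_D \bigr\rangle
      \qquad \text{for all } D \subseteq S.
    \]
  \end{enumerate}
  The same holds for the elements $w$ of $W \rtimes \Aut(W,S)$ and
  their classes under conjugation by $W$.
\end{Theorem}

The character $\varphi_w$ is given explicitly in
Definition~\ref{def:phi}.  For permutations it is the one that defines
the higher Lie characters, and for involutions it is the character of
Kottwitz~\cite{Kottwitz}.  The proof needs no classification of
conjugacy classes and no machine computation.  The list of finite
Coxeter graphs enters only through Lemma~\ref{la:graph} and the fact
that these graphs are forests.

One linear character for each centralizer also appears in the
conjecture of Lehrer and Solomon~\cite{LS}, as refined by Douglass,
Pfeiffer and R\"ohrle~\cite{DPR}; see also~\cite{BDPR}.  That is a
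different statement, which we neither use nor prove.  It prescribes
sums of values $\varphi_w(z)$ over $w$ for fixed $z$, whereas
Theorem~\ref{thm:main} determines sums over $z$ for fixed $w$.

Section~\ref{sec:atoms} deals with the minimal parabolic subgroups
normalized by $w$.  In Section~\ref{sec:characters} we construct
$\varphi_w$ and find the $w$-stable parabolic subgroups on which it is
trivial.  Theorem~\ref{thm:main} is deduced in
Section~\ref{sec:descents}, which also contains examples.
Section~\ref{sec:applications} has three applications to finite $W$.
The first is a formula for the characters of the Eulerian
representations, as asked for by Brauner~\cite[Question~6.2]{Brauner}.
The second shows that the weight function in the formula of Blair and
Lehrer~\cite{BlairLehrer} for equivariant Poincar\'e polynomials can be
taken to be a linear character.  The third answers a question of
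Fulman~\cite{Fulman} for all Weyl groups and all classes.

\section{Preliminaries.}
\label{sec:prelim}

We first fix notation and collect some facts on parabolic subgroups.
General references are \cite{Bourbaki, GePf, Krammer}.

Let $V$ be the geometric representation of $W$, with its invariant
bilinear form, its basis $\Delta = \{\alpha_s : s \in S\}$ and its root
system $\Phi = \Phi^+ \sqcup -\Phi^+$.  The group
$\Wt = W \rtimes \Aut(W,S)$ acts on $V$ and on $\Phi$.  For
$w \in \Wt$, let $\ell(w)$ be the number of positive roots which $w$
makes negative.  It is finite, and we define $\DD(w)$ and
$X_J \subseteq \Wt$ as before.  With the usual meaning of $\Delta_J$,
$\Phi_J$ and $V_J$, we have
\[
  w \in X_J \iff \Phi_J \cap w\Phi^+ = \Phi_J^+,
\]
and each element of $\Wt$ has a unique expression $ux$ with
$u \in W_J$ and $x \in X_J$.  If $W_J$ is finite, $w_J$ denotes its
longest element.

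A \emph{parabolic subgroup} $P$ is a conjugate of some $W_J$.  We write
$\Phi_P$ for the set of roots whose reflections lie in $P$, and $V_P$
for their span.  Then $\Phi_P = \Phi \cap V_P$, so that $P \leq Q$ if
and only if $V_P \subseteq V_Q$.  The intersection of two parabolic
subgroups is parabolic.  The \emph{positive systems} of $P$ are the
sets $\Phi_P \cap x\Phi^+$ with $x \in W$, and $P$ permutes them simply
transitively.

Suppose that $P$ is finite.  Then the form is positive definite on
$V_P$, we have $V = V_P \oplus V_P^{\perp}$, and $P$ acts trivially on
$V_P^{\perp}$.  We put $E_P = V_P \otimes \C$.  The pointwise stabilizer
in $P$ of a subset of $E_P$ is a parabolic subgroup, generated by the
reflections in the roots of $P$ orthogonal to that subset.  A vector of
$E_P$ is \emph{regular} if it is orthogonal to no root of $P$.  Each
regular vector of $V_P$ determines a positive system of~$P$.

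\begin{Definition}
  Let $w \in \Wt$.  A parabolic subgroup $P$ is \emph{$w$-stable} if
  $wPw^{-1} = P$.  It is \emph{quasi-split} for $w$ if, in addition, $w$
  stabilizes a positive system of $P$.
\end{Definition}

\begin{Lemma} \label{la:split}
  Let $w \in \Wt$.
  \begin{enumerate}
  \item If $P$ is quasi-split, then $C_P(w)$ permutes the $w$-stable
    positive systems of $P$ simply transitively.
  \item If $w\Delta_J = \Delta_J$, then $C_{W_J}(w)$ is generated by the
    elements $w_K$, where $K$ runs over the orbits of $w$ on $J$ for
    which $W_K$ is finite.
  \end{enumerate}
\end{Lemma}

\begin{proof}
  Both parts are well known.  If $\Pi$ is a $w$-stable positive system
  and $x \in P$, then $wx\Pi = wxw^{-1}\Pi$, which equals $x\Pi$
  exactly when $x$ commutes with $w$.  This gives~(i).  If
  $1 \neq x \in C_{W_J}(w)$, then $\DD(x)$ contains an orbit $K$.  Hence
  $W_K$ is finite and $\ell(w_K x) < \ell(x)$, and (ii) follows by
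  induction.
\end{proof}

\begin{Theorem}[{\cite[Proposition 5.5]{Deodhar}}; see also \cite{BrinkHowlett}]
  \label{thm:deodhar}
  Let $y \in W$ and $K, K' \subseteq S$ satisfy
  $y\Delta_K = \Delta_{K'}$.  Then there are subsets
  $K = K_0, \dots, K_r = K'$ of $S$ and a factorization
  $y = y_r \dotsm y_1$ with $y_i \Delta_{K_{i-1}} = \Delta_{K_i}$, in
  which each $y_i$ has the form $w_L w_{L \setminus \{s\}}$.  Here
  $s \notin K_{i-1}$, the set $L$ is the connected component of
  $K_{i-1} \cup \{s\}$ containing $s$, and $W_L$ is finite.
\end{Theorem}

\begin{Lemma} \label{la:graph}
  Let $W_K$ be finite and let $y \in W$ satisfy $y\Delta_K = \Delta_K$.
  Then the induced automorphism of the Coxeter graph of $K$ preserves
  every component which is not of type $A$, and it fixes both ends of
  every edge with an even label.
\end{Lemma}

\begin{proof}
  If $W_L$ is finite, then $-w_L$ permutes $\Delta_L$ and preserves each
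  component of $L$.  It is nontrivial only on components of type $A_n$,
  $D_n$, $E_6$ or $I_2(m)$ with $m$ odd.  Thus it fixes each branch
  vertex, preserves each edge with label at least $4$, and fixes the
  ends of such an edge if the label is even.  The factor $y_i$ in
  Theorem~\ref{thm:deodhar} acts as $(-w_L)(-w_{L \setminus \{s\}})$ on
  $\Delta_{L \setminus \{s\}}$ and trivially on the rest of
  $\Delta_{K_{i-1}}$.  So each $y_i$, and hence $y$, has the same three
  properties.  A component not of type $A$ contains a branch vertex or
  an edge with label at least~$4$.
\end{proof}

\section{Atoms.}
\label{sec:atoms}

In this section and the next we fix $w \in \Wt$.  We write
$Z = C_W(w)$, and $Z_P = Z \cap P$ for a parabolic subgroup $P$.

\begin{Definition}
  An \emph{atom} is a minimal member of the set of nontrivial finite
  $w$-stable parabolic subgroups.  An atom $P$ is \emph{elliptic} if
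  $w$ fixes no nonzero vector of~$V_P$.
\end{Definition}

The group $Z$ permutes the atoms by conjugation, and distinct atoms
intersect trivially.  For an atom $P$, the element $w$ is an isometry of
the Euclidean space $V_P$, so it is diagonalizable on $E_P$.

\begin{Lemma} \label{la:atom}
  Let $P$ be an atom.
  \begin{enumerate}
  \item Every eigenvector of $w$ in $E_P$ is regular, and the eigenspaces
    of $w$ in $E_P$ are lines.
  \item The group $Z_P$ is cyclic and nontrivial, and it acts faithfully
    on each of these lines.  In particular, $(z-1)V = V_P$ for
    $1 \neq z \in Z_P$.
  \item $P$ is quasi-split if and only if it is not elliptic.
  \end{enumerate}
\end{Lemma}

\begin{proof}
  (i) The stabilizer in $P$ of an eigenvector is a $w$-stable parabolic
  subgroup different from $P$, so it is trivial.  An eigenspace of
  dimension at least $2$ would contain a nonzero vector orthogonal to a
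  given root.

  (ii) The group $Z_P$ preserves each eigenline.  By (i) it acts on it
  faithfully, and so it is cyclic.  Suppose that $Z_P = 1$.  Then $w$
  has $\Size{P}$ conjugates under $P$, and these fill the coset $Pw$.
  But some element of $Pw$ stabilizes a positive system of $P$, and
  therefore commutes with the corresponding longest element of $P$.
  This is a contradiction.

  (iii) The sum of the roots in a $w$-stable positive system is a
  nonzero fixed vector.  Conversely, a nonzero fixed vector is regular
  by (i), and it determines a $w$-stable positive system.
\end{proof}

\begin{Lemma} \label{la:finite}
  There are at most $\ell(w)$ elliptic atoms.  The groups $Z_P$, for $P$
  an elliptic atom, generate a finite normal subgroup $Z_0$ of $Z$.
\end{Lemma}

\begin{proof}
  If $P$ is elliptic, then $\Phi_P \cap \Phi^+$ is not $w$-stable, so it
  contains a root which $w$ makes negative.  Distinct atoms have no root
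  in common, which gives the first claim.  The second follows from
  Dietzmann's lemma~\cite[14.5.7]{Robinson}: a finite set of elements
  of finite order which is closed under conjugation generates a finite
  normal subgroup.
\end{proof}

The subspaces $V_P$ and $V_Q$ of distinct atoms can intersect
nontrivially, as they do for a $6$-cycle in $\Sym_6$.  The next two
results control such intersections one prime at a time.

\begin{Lemma} \label{la:rigid}
  Let $P$ be an elliptic atom, let $p$ be a prime divisor of
  $\Size{Z_P}$, and let $y \in Z$ be an element of order $p$ which
  normalizes $P$.  Then $y$ acts on $V_P$ either trivially or without
  nonzero fixed vectors.
\end{Lemma}

\begin{proof}
  Suppose that $y$ is nontrivial on $V_P$ and fixes a nonzero vector.
  Its fixed space in $E_P$ is $w$-stable, so by Lemma~\ref{la:atom}(i) it
  is orthogonal to no root of $P$.  Hence $y$ fixes a regular vector of
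  $V_P$.  After conjugating $w$, $y$ and $P$ by an element of $W$, we may
  assume that $P = W_K$ and $y\Delta_K = \Delta_K$.  Since $P$ is an
  atom, $w$ permutes its irreducible components $P_1, \dots, P_k$ in a
  single cycle.  As $y$ commutes with $w$, it normalizes either all of
  them or none.

  Suppose that $y$ normalizes $P_1$.  The Coxeter graph of $P_1$ is a
  tree.  So $y$ fixes a simple root, or it exchanges two simple roots
  $\alpha$, $\beta$ joined by an edge.  In the second case the label of
  the edge is odd, by Lemma~\ref{la:graph}, and thus $\alpha + \beta$ is
  a multiple of a root.  In both cases $y$ fixes a root of $P$.  The
  nonzero $w$-stable subspace $(y-1)E_P$ is orthogonal to this root,
  contrary to Lemma~\ref{la:atom}(i).

  Hence $y$ normalizes no component.  By Lemma~\ref{la:graph}, the
  components have type $A_{m-1}$ for some $m \geq 2$.  Let $h$ be the
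  restriction of $w^k$ to $V_{P_1}$.  It normalizes no proper nontrivial
  parabolic subgroup of $P_1$, since the $w$-conjugates of such a
  subgroup would generate a smaller $w$-stable parabolic subgroup than
  $P$.  It fixes no nonzero vector $v$, since $w$ would fix
  $v + wv + \dots + w^{k-1}v$.  So if $m = 2$, then $h = -1$.  If
  $m \geq 3$, then $h = \pm c$ for a permutation $c \in \Sym_m$ which
  preserves only the two trivial set partitions of $\{1, \dots, m\}$.
  Then $c$ is an $m$-cycle and $m$ is a prime.  In both cases the
  centralizer of $h$ in the group of isometries of $\Phi_{P_1}$ is
  $\Span{h, -1}$, and $Z_P \cong C_{P_1}(h)$ has prime order $m$.  Thus
  $m = p$.

  Let $\bar{w}$ be the restriction of $w$ to $V_P$, and let $\Gamma$ be
  its centralizer in the group of isometries of $\Phi_P$.  An element of
  $\Gamma$, multiplied by a suitable power of $\bar{w}$, preserves
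  $V_{P_1}$.  It is then determined by its restriction to $V_{P_1}$,
  which lies in $\Span{h, -1}$.  Therefore $\Gamma = \Span{\bar{w}, -1}$.
  The Sylow $p$-subgroup of this abelian group is cyclic: this is clear
  for odd $p$, and for $p = 2$ we have $-1 = \bar{w}^k$.  So $\Gamma$ has
  only one subgroup of order $p$, and $y$ acts on $V_P$ like a nontrivial
  element of $Z_P$.  By Lemma~\ref{la:atom}(ii) it has no nonzero fixed
  vector, a contradiction.
\end{proof}

\begin{Proposition} \label{pro:overlap}
  Let $P$ be an elliptic atom and let $Q$ be an atom with
  $E_P \cap E_Q \neq 0$.  If $\Size{Z_P}$ and $\Size{Z_Q}$ have a common
  prime divisor, then $Q$ is conjugate to $P$ under~$Z$.
\end{Proposition}

\begin{proof}
  Let $p$ be a common prime divisor, and let $L$ be an eigenline of $w$
  in $E_P \cap E_Q$.  The group $G = \Span{Z_P, Z_Q}$ preserves $L$, and
  it is finite because it lies in $Z_0 Z_Q$.  If $R$ is a $G$-conjugate
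  of $P$ or of $Q$, then $L \subseteq E_R$, and $Z_R$ has a unique
  subgroup $A_R$ of order $p$.  We claim that
  \begin{equation} \label{eq:claim}
    \text{if $A_R$ normalizes $A_P$, then $R = P$.}
  \end{equation}
  Indeed, let $y$ generate $A_R$.  By Lemma~\ref{la:atom}(ii), $A_P$
  determines $V_P$, so $y$ normalizes $P$.  Moreover, $y$ acts
  nontrivially on $L \subseteq E_P$.  Lemma~\ref{la:rigid} gives
  $V_P = (y-1)V_P \subseteq V_R$.  Hence $P \leq R$, and $P = R$ since
  $R$ is an atom.

  Replacing $Q$ by a $G$-conjugate, we may assume that $A_P$ and $A_Q$
  lie in one Sylow $p$-subgroup $\Sigma$ of $G$.  Let
  $N = N_{\Sigma}(A_P)$.  If $N \neq \Sigma$, then some
  $x \in \Sigma \setminus N$ normalizes $N$.  Then $xA_Px^{-1} \leq N$,
  so that $xPx^{-1} = P$ by \eqref{eq:claim}, which contradicts
  $x \notin N$.  Thus $N = \Sigma$ contains $A_Q$, and \eqref{eq:claim}
  gives $Q = P$.
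\end{proof}

\section{Characters.}
\label{sec:characters}

The linear characters of a complex reflection group are afforded by
products of roots; see Stanley~\cite{Stanley}.  We imitate this
construction in $Z$, with eigenlines of elliptic atoms in place of
roots.

For an elliptic atom $P$, let $L_P$ be the eigenline of $w$ in $E_P$
whose eigenvalue $e^{i\theta}$ has the smallest angle $\theta > 0$.
For a prime $p$, let
\[
  \LL_p = \{L_P : P \text{ is an elliptic atom and } p \text{ divides } \Size{Z_P}\}.
\]
This is a set, so a line that belongs to several atoms is counted once.
It is finite and $Z$-stable.  Hence $Z$ acts on the product of the lines
in $\LL_p$, a line in the symmetric algebra of $V \otimes \C$, by a
linear character $\chi_p$.  This character has finite order, as it
factors through the action of $Z$ on the finitely many roots of elliptic
atoms.  Let $\chi_p'$ be its $p$-part, that is, the character of
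$p$-power order such that $\chi_p/\chi_p'$ has order prime to $p$.  For
almost all $p$ it is trivial.

If $w$ has infinite order, we need one more factor, built from roots
that are odd in the sense of Krammer~\cite{Krammer}.  Let $\Omega$ be
the set of roots $\alpha$ such that $w^n\alpha > 0$ and
$w^{-n}\alpha < 0$ for all large $n$.  The $w$-orbits in $\Omega$ are
infinite, and an element of $W$ changes the sign of only finitely many
roots.  So $Z$ permutes $\Omega$, and $\Omega$ does not change when
$\Phi^+$ is replaced by $x\Phi^+$ with $x \in W$.  Let $\eta$ be the
characteristic function of $\Phi^+$, and set
\[
  b(z) = \sum_{\alpha \in \Omega} \bigl(\eta(z\alpha) - \eta(\alpha)\bigr),
  \qquad z \in Z.
\]
Only finitely many terms are nonzero, and $b \colon Z \to \Z$ is a
homomorphism.  It does not change when $\eta$ is altered at finitely
many roots.  If $w$ has finite order, then $\Omega = \emptyset$ and
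$b = 0$.

\begin{Definition} \label{def:phi}
  The linear character $\varphi_w$ of $Z = C_W(w)$ is given by
  \[
    \varphi_w(z) = 2^{b(z)} \prod_p \chi_p'(z).
  \]
\end{Definition}

By the preceding remarks, $\varphi_{xwx^{-1}}(xzx^{-1}) = \varphi_w(z)$
for all $x \in W$.

\begin{Proposition} \label{pro:values}
  Let $Q$ be an atom.  If $Q$ is elliptic, then the restriction of
  $\varphi_w$ to $Z_Q$ is the faithful character afforded by $L_Q$.
  Otherwise this restriction is trivial.
\end{Proposition}

\begin{proof}
  The homomorphism $b$ vanishes on the finite group $Z_Q$, and $\chi_p'$
  is trivial on $Z_Q$ unless $p$ divides $\Size{Z_Q}$.  Let $p$ be such a
  prime and let $z \in Z_Q$.

  The value $\chi_p(z)$ is a product over the orbits of $\Span{z}$ on
  $\LL_p$.  The orbit of $L$, of length $k$ say, contributes the scalar
  by which $z^k$ acts on $L$.  If $L \not\subseteq E_Q$, then $L$ has a
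  nonzero projection to $E_Q^{\perp}$, where $z$ acts trivially, so this
  scalar is $1$.

  Suppose that $L = L_P$ lies in $E_Q$, where $P$ is elliptic and $p$
  divides $\Size{Z_P}$.  By Proposition~\ref{pro:overlap}, $Q$ is
  conjugate to $P$ under $Z$.  Hence $w$ has the same eigenvalues on
  $E_Q$ as on $E_P$.  So $Q$ is elliptic, and $L = L_Q$ by
  Lemma~\ref{la:atom}(i).  Conversely, if $Q$ is elliptic, then
  $L_Q \in \LL_p$.

  Thus $\chi_p$ restricts on $Z_Q$ to the character afforded by $L_Q$ if
  $Q$ is elliptic, and to the trivial character otherwise.  Since a
  character of $Z_Q$ is the product of its $p$-parts, the claim follows.
\end{proof}

\begin{Theorem} \label{thm:trivial}
  Let $P$ be a $w$-stable parabolic subgroup.  Then $\varphi_w$ is
  trivial on $Z_P$ if and only if $P$ is quasi-split.
\end{Theorem}

\begin{proof}
  Suppose first that $P$ is quasi-split.  After conjugation,
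  $P = W_J$ and $w\Delta_J = \Delta_J$.  By Lemma~\ref{la:split}(ii) it
  suffices to show that $\varphi_w(w_K) = 1$ for each orbit $K$ of $w$ on
  $J$ with $W_K$ finite.  Let $Q$ be an atom in $W_K$.  By the same lemma
  $Z \cap W_K = \{1, w_K\}$, and as $Z_Q \neq 1$ we get $w_K \in Z_Q$.
  The positive system $\Phi_Q \cap \Phi_J^+$ is $w$-stable, so $Q$ is not
  elliptic.  Proposition~\ref{pro:values} gives $\varphi_w(w_K) = 1$.

  Now suppose that $P = W_J$ is not quasi-split.  On $V_J$ the element
  $w$ acts like $u\delta$ for some $u \in W_J$ and
  $\delta \in \Aut(W_J, J)$.  We distinguish three cases, of which only
  the first occurs for finite $W$.

  \emph{Case 1: $P$ is finite.}  Let $U$ be the fixed space of $w$ in
  $V_P$ and let $R$ be its pointwise stabilizer in $P$.  Since $U$
  contains no regular vector, it is orthogonal to some root of $P$, and
  so $R \neq 1$.  The group $R$ is $w$-stable and $V_R$ is orthogonal to
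  $U$.  Hence any atom $Q \leq R$ is elliptic, and $\varphi_w$ is
  nontrivial on $Z_Q \leq Z_P$.

  \emph{Case 2: $P$ is infinite and $u\delta$ has finite order $d$.}  Let
  $f_0$ be the linear form on $V_J$ with value $1$ on $\Delta_J$, and let
  $f = \sum_{j=0}^{d-1} f_0 \circ w^j$.  Then $f$ is $w$-invariant and
  positive on all but finitely many roots in $\Phi_J^+$.  So it lies in
  the Tits cone of $W_J$, and after conjugation in $W_J$ we may assume
  that $f \geq 0$ on $\Delta_J$.  The roots of $\Phi_J$ on which $f$
  vanishes then form a finite $w$-stable set $\Phi_K$ with
  $K \subseteq J$.  For $v \in W_K$ we have
  \[
    v\Phi_J^+ = \{\alpha \in \Phi_J : f(\alpha) > 0\} \cup v\Phi_K^+.
  \]
  Hence $W_K$ is not quasi-split, and Case~1 applies to $W_K \leq P$.

  \emph{Case 3: $u\delta$ has infinite order.}  We first show that
  $\Omega$ meets $\Phi_J$.  Since $w$ changes the sign of only finitely
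  many roots, only finitely many $w$-orbits in $\Phi_J$ contain roots of
  both signs, and along each infinite orbit the sign is eventually
  constant in both directions.  If $\Omega \cap \Phi_J$ were empty, the
  two limiting signs would always agree, since otherwise the orbit or its
  negative lies in $\Omega$.  There would then be a finite set
  $B \subseteq \Phi_J$ outside of which the sign is constant on each
  orbit.  Every power of $u\delta$ would change the sign of at most
  $2\Size{B}$ roots of $\Phi_J$.  This is impossible, as
  $W_J \rtimes \Span{\delta}$ has only finitely many elements of bounded
  length.

  Let $m$ be the order of $\delta$ and let $z = (u\delta)^m$.  Then $z$
  lies in $W_J$ and commutes with $w$.  It changes no signs outside
  $\Phi_J$, and on $\Phi_J$ it acts like $w^m$.  So each $w$-orbit in
  $\Omega \cap \Phi_J$ contributes $m$ to $b(z)$, and the other orbits
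  contribute $0$.  Thus $\Size{\varphi_w(z)} = 2^{b(z)} > 1$.
\end{proof}

For a finite $w$-stable parabolic subgroup $P$, the theorem and
Lemma~\ref{la:split}(i) give
\begin{equation} \label{eq:sum}
  \sum_{z \in Z_P} \varphi_w(z)
  = \text{the number of $w$-stable positive systems of $P$}.
\end{equation}

\section{Descents.}
\label{sec:descents}

The passage from stable parabolic subgroups to the sets $X_J$ is made by
the next proposition.  It is a form of the theory of partial conjugation
of B\'edard~\cite{Bedard}, Lusztig~\cite{Lusztig} and He~\cite{He}, and
we include a direct proof.

\begin{Proposition} \label{pro:partial}
  Let $w \in \Wt$ and $J \subseteq S$, and let
  $P = \bigcap_{n \in \Z} w^n W_J w^{-n}$.
  \begin{enumerate}
  \item $P$ is a $w$-stable parabolic subgroup, and
    $C_{W_J}(w) = C_P(w)$.
  \item The map $u \mapsto \Phi_P \cap u\Phi^+$ is a bijection from
    $\{u \in W_J : u^{-1}wu \in X_J\}$ to the set of $w$-stable positive
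    systems of $P$.
  \end{enumerate}
\end{Proposition}

\begin{proof}
  (i) The subspaces $U_n = V_J \cap wV_J \cap \dots \cap w^nV_J$
  decrease, and $U_{n+1} = V_J \cap wU_n$.  Choose $r$ with
  $U_{r+1} = U_r$.  Then $U_r \subseteq wU_r$, so $U_r$ is $w$-stable.
  The parabolic subgroup $\bigcap_{n=0}^r w^nW_Jw^{-n}$ has the roots
  $\Phi \cap U_r$.  It is therefore $w$-stable and equal to $P$.  An
  element of $W_J$ which commutes with $w$ lies in every $w^nW_Jw^{-n}$.

  (ii) Define $T \colon W_J \to W_J$ by $wu \in T(u)X_J$.  Then
  $u^{-1}wu \in X_J$ if and only if $T(u) = u$.  For $\alpha \in \Phi_J$
  we have
  \begin{equation} \label{eq:T}
    \alpha \in T(u)\Phi^+ \iff w^{-1}\alpha \in u\Phi^+,
  \end{equation}
  while a root outside $\Phi_J$ lies in $u\Phi^+$ exactly when it is
  positive.  For $\alpha \in \Phi_J \setminus \Phi_P$, let $k(\alpha)$ be
  the least $k \geq 1$ with $w^{-k}\alpha \notin \Phi_J$.  By the proof
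  of (i), $k(\alpha) \leq r$.  Iterating \eqref{eq:T}, we find for
  $n \geq r$ that
  \begin{align*}
    \alpha \in T^n(u)\Phi^+ &\iff w^{-k(\alpha)}\alpha > 0
      && \text{for } \alpha \in \Phi_J \setminus \Phi_P, \\
    \alpha \in T^n(u)\Phi^+ &\iff w^{-n}\alpha \in u\Phi^+
      && \text{for } \alpha \in \Phi_P.
  \end{align*}
  If $T(u) = u$, then $\Phi_P \cap u\Phi^+$ is $w$-stable by
  \eqref{eq:T}.  By the first equivalence it determines
  $\Phi_J \cap u\Phi^+$, and hence $u$.  Conversely, let $\Pi$ be a
  $w$-stable positive system of $P$, and choose $u \in P$ with
  $\Pi = \Phi_P \cap u\Phi^+$.  The two equivalences show that
  $T^{r+1}(u) = T^r(u)$ and that $\Phi_P \cap T^r(u)\Phi^+ = \Pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  (i) Let $w \in \Wt$ and let $P$ be as in
  Proposition~\ref{pro:partial}.  Then $w$ has a $W_J$-conjugate in $X_J$
  if and only if $P$ is quasi-split.  By Theorem~\ref{thm:trivial}, this
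  means that $\varphi_w$ is trivial on $C_P(w) = C_{W_J}(w)$.  The
  bijection of the proposition commutes with the left action of $C_P(w)$.
  So by Lemma~\ref{la:split}(i) the elements $u \in W_J$ with
  $u^{-1}wu \in X_J$, if there are any, form a single coset $C_P(w)u$,
  and all of them give the same conjugate.

  (ii) Let $Z = C_W(w)$.  The orbits of $W_J$ on $C$ correspond to the
  double cosets $W_JxZ$.  By Mackey's formula,
  $\langle \Ind_Z^W \varphi_w, \pi_J \rangle$ is the number of double
  cosets for which $\varphi_{xwx^{-1}}$ is trivial on
  $W_J \cap xZx^{-1}$.  By (i) and Frobenius reciprocity,
  \begin{equation} \label{eq:count}
    \Size{C \cap X_J}
    = \bigl\langle \Ind_Z^W \varphi_w,\, \pi_J \bigr\rangle
    = \frac{1}{\Size{Z}} \sum_{z \in Z} \varphi_w(z)\, \pi_J(z).
  \end{equation}
  As $X_{S \setminus I}$ consists of the elements with descent set
  contained in $I$, inclusion and exclusion completes the proof.
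\end{proof}

For infinite $W$, part~(i) takes the place of the numerical statement.
The module induced from $\varphi_w$ is a direct sum of lines indexed by
$C$, and by (i) the lines indexed by $C \cap X_J$ give a basis of its
$W_J$-coinvariants, for every $J \subseteq S$.

The following examples are not needed in the sequel.

\subsection{Type \texorpdfstring{$A$}{A}.}

Let $w \in \Sym_n$.  There is one elliptic atom for each cycle $c$ of $w$
and each prime $p$ dividing its length $m$, namely the Young subgroup
whose blocks are the orbits of $c^{m/p}$.  Its line is the eigenline of
$c$ for $e^{2\pi i/m}$.  So $\varphi_w(c) = e^{2\pi i/m}$, and $\varphi_w$
has value $1$ on the involutions in $C_W(w)$ which just exchange two
cycles.  Thus $\Ind \varphi_w$ is the higher Lie character.  An orbit of
$W_J$ on $C$ is a multiset of necklaces, and $\varphi_w$ is trivial on its
stabilizer exactly when all the necklaces are primitive.  So
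Theorem~\ref{thm:main} reduces to the bijection and the formula
of~\cite{GR}.

\subsection{Types \texorpdfstring{$B$}{B} and \texorpdfstring{$D$}{D}.}

Let $w$ be a signed permutation.  In $W(B_n)$, a positive cycle gives the
same elliptic atoms as in type $A$.  A negative $m$-cycle gives one of
type $A_{p-1}^{m/p}$ for each odd prime $p$ dividing $m$, or one of type
$B_m$ if $m$ is a power of $2$.  Each pair of negative $m$-cycles gives
$2m$ further elliptic atoms, of type $A_1^m$.  The resulting values of
$\varphi_w$ on generators of the centralizer are as follows.
\[
\begin{array}{ll}
  \hline
  z & \varphi_w(z) \\
  \hline
  \text{a positive $m$-cycle of $w$} & e^{2\pi i/m} \\
  \text{$-1$ on the support of a positive $m$-cycle} & (-1)^{m-1} \\
  \text{an involution exchanging two positive cycles} & 1 \\
  \text{a negative $m$-cycle of $w$, $m = 2^k$} & e^{\pi i/m} \\
  \text{any other negative $m$-cycle of $w$} & \text{the odd order part of } e^{\pi i/m} \\
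  \text{an involution exchanging two negative cycles} & -1 \\
  \hline
\end{array}
\]
In $W(D_n)$, the atom of type $B_m$ becomes one of type $D_m$ if
$m \geq 2$, and it disappears if $m = 1$.  So $\varphi_w$ is obtained by
changing the value on negative $1$-cycles to $1$ and restricting to
$W(D_n)$.

\subsection{Involutions.}

If $w^2 = 1$, then by Lemma~\ref{la:atom}(i) the elliptic atoms have rank
one, and they correspond to the positive roots $\alpha$ with
$w\alpha = -\alpha$.  So $\varphi_w$ is the character afforded by the
product of these roots, which is the character of
Kottwitz~\cite{Kottwitz}.  For involutions in Weyl groups,
\eqref{eq:count} also follows from his conjecture on left cells, whose
case by case proof was completed in~\cite{GeckHalls}.

\subsection{Cuspidal Classes.}

Let $W$ be finite and let $w$ be cuspidal, so that it fixes no nonzero
vector.  Then only the trivial subgroup is quasi-split, and
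\eqref{eq:count} is the number of regular orbits of $C_W(w)$ on the cosets
of $W_J$.  For example, a Coxeter element of $W(E_8)$ has an irreducible
characteristic polynomial, so its only atom is $W$.  Its class therefore
satisfies $\Size{C \cap X_J} = \Size{W : W_J}/30$ for all $J \neq S$.

\section{Applications.}
\label{sec:applications}

From now on $W$ is finite of rank $n$, and $X_J$ is taken inside $W$.  We
fix $w \in W$, with class $C$ and centralizer $Z$, and we write $V^z$ for
the fixed space of $z \in W$.

\subsection{The Descent Algebra.}

The elements $x_J = \sum_{x \in X_J} x^{-1}$ form a basis of a subalgebra
of $\C W$, and $\theta \colon x_J \mapsto \pi_J$ is a homomorphism from it
to the algebra of class functions~\cite{Solomon1976}.  The \emph{shape} of
an element of $W$ is the conjugacy class of the smallest parabolic subgroup
containing it.  Bergeron, Bergeron, Howlett and Taylor~\cite{BBHT}
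constructed orthogonal idempotents $e_{\lambda}$ in this algebra such that
$\theta(e_{\lambda})$ is the characteristic function of the elements of
shape $\lambda$; see also~\cite{BHS}.  Let $\rho_{\lambda}$ be the
character of $e_{\lambda}\C W$.  These modules, and their sums over the
shapes of a given rank, are the Eulerian representations
of~\cite{Brauner}.

\begin{Theorem} \label{thm:eulerian}
  The value $\rho_{\lambda}(w)$ is the sum of $\varphi_w(z)$ over all
  $z \in C_W(w)$ of shape~$\lambda$.
\end{Theorem}

\begin{proof}
  The trace of the map $h \mapsto x_J h w$ on $\C W$ is the number of
  $h \in W$ with $hwh^{-1} \in X_J$, which is
  $\Size{Z}\Size{C \cap X_J}$.  By \eqref{eq:count} and linearity, the
  trace of $h \mapsto ahw$ is $\sum_{z \in Z} \varphi_w(z)\,\theta(a)(z)$
  for every $a$ in the descent algebra.  Take $a = e_{\lambda}$.
\end{proof}

The conjecture of \cite{DPR} asks for characters with $\varphi_z(w)$ in
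place of $\varphi_w(z)$ in this sum.  Ours do not have that property in
general: in type $I_2(5)$, both classes of rotations induce the character
of $V$.

\subsection{The Reflection Arrangement.}

Let $M$ be the complement of the reflecting hyperplanes in $V \otimes \C$.
Let $\mu_w$ be the M\"obius function of the lattice of $w$-stable
intersections of reflecting hyperplanes, ordered by reverse inclusion.
Orlik and Solomon~\cite{OrlikSolomon} proved that
\begin{equation} \label{eq:os}
  \sum_{j} \tr\bigl(w, H^j(M, \C)\bigr)\, t^j
  = \sum_{Y} \mu_w(V, Y)\, (-t)^{n - \dim Y};
\end{equation}
see also \cite[\S 2]{BDPR}.  Lehrer~\cite{Lehrer}, for special elements,
and Blair and Lehrer~\cite{BlairLehrer}, in general, rewrote this as a
weighted sum over the centralizer of $w$.  For Coxeter groups we can take
the weight to be a linear character.  Let $\alpha_w(z)$ be the determinant
of $z \in Z$ on~$V^w$.

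\begin{Theorem} \label{thm:poincare}
  We have
  \[
    \sum_{j} \tr\bigl(w, H^j(M, \C)\bigr)\, t^j
    = \sum_{z \in C_W(w)} \alpha_w(z)\, \varphi_w(z)\, (-t)^{n - \dim V^z}.
  \]
\end{Theorem}

\begin{proof}
  Let $\psi = \alpha_w \varphi_w$ and let $Q$ be an atom.  On $Z_Q$, the
  character $\alpha_w$ is the determinant on $V^w \cap V_Q$.  By
  Lemma~\ref{la:atom}, it is trivial if $Q$ is elliptic and faithful
  otherwise.  By Proposition~\ref{pro:values}, $\psi$ is nontrivial on
  $Z_Q$ in both cases.  So it is nontrivial on $Z_P$ for every $w$-stable
  parabolic subgroup $P \neq 1$.

  For $z \in Z$, the subspace $V^z$ is a $w$-stable intersection of
  reflecting hyperplanes.  For such an intersection $Y$, let $m(Y)$ be the
  sum of $\psi(z)$ over all $z \in Z$ with $V^z = Y$.  If $P$ is the
  pointwise stabilizer of $Y$, then
  $\sum_{Y' \supseteq Y} m(Y') = \sum_{z \in Z_P} \psi(z)$.  This is $1$
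  for $Y = V$ and $0$ otherwise.  Hence $m(Y) = \mu_w(V,Y)$, and the claim
  follows from \eqref{eq:os}.
\end{proof}

\subsection{Shuffles and Semisimple Orbits.}

Let $p_J(q)$ be the characteristic polynomial of the arrangement which the
reflecting hyperplanes cut out on the fixed space of $W_J$, and let $r_J$
be its number of regions.  Fulman~\cite{Fulman} studied the signed measure
\[
  H_q(x) = q^{-n} \sum_{J \,:\, x \in X_J} \frac{p_J(q)}{r_J},
  \qquad x \in W,
\]
which for the symmetric group describes a riffle shuffle with $q$
packets.

Suppose that $W$ is the Weyl group of a split, simply connected,
semisimple group over $\F_q$.  Let $\ft$ be the Lie algebra of a split
maximal torus, over $\overline{\F}_q$, and let $F$ be its Frobenius map.
As in \cite{Fulman}, we assume that the characteristic is good and
\emph{regular}, which means that reduction preserves the intersection
lattice of the root hyperplanes and the dimensions of its members.  The
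stabilizer $W_a$ of $a \in \ft$ is then generated by the reflections in the
roots vanishing at $a$, by~\cite{Steinberg}.  So $W_a$ is parabolic, and
$\dim \ft^z = \dim V^z$ for all $z \in W$.

The $F$-stable semisimple orbits in the Lie algebra correspond to the $q^n$
$F$-stable orbits $O$ of $W$ on $\ft$.  For each $O$, the group $W$ acts
simply transitively on the pairs $(a, \Pi)$, where $a \in O$ and $\Pi$ is a
positive system of $W_a$.  For each pair there is a unique $x \in W$ with
$xF(a) = a$ and $x\Pi = \Pi$.  These elements form one conjugacy class, the
\emph{type} of $O$.  It is the class of a maximally split torus in the
centralizer of a rational point of the semisimple orbit.

Fulman asked whether the type of a uniformly chosen orbit is distributed
according to $H_q$.  He confirmed this in types $A$ and $B$, and for the
identity class in all types.  The case of type $A$ goes back to Diaconis,
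McGrath and Pitman~\cite{DMP}.

\begin{Theorem} \label{thm:shuffle}
  For every finite Coxeter group $W$ and every class $C$,
  \[
    q^n \sum_{x \in C} H_q(x)
    = \frac{1}{\Size{Z}} \sum_{z \in Z} \varphi_w(z)\, q^{\dim V^z}.
  \]
  For a Weyl group in good and regular characteristic, this is the number
  of $F$-stable semisimple orbits of type $C$.
\end{Theorem}

\begin{proof}
  The value $\pi_J(z)$ is the number of faces of type $J$ of the reflection
  arrangement which lie in $V^z$.  Group these faces by the subspace $Y$
  they span.  Each $Y \subseteq V^z$ in the intersection lattice then
  contributes the characteristic polynomial of the arrangement on $Y$ to
  $\sum_J \pi_J(z)\, p_J(q)/r_J$.  By M\"obius inversion these polynomials
  add up to $q^{\dim V^z}$.  The first claim now follows from
  \eqref{eq:count}.

  Let $N$ be the number of orbits of type $C$.  We count the triples
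  $(a, \Pi, x)$ with $a \in \ft$ and $x \in C$, such that $xF(a) = a$ and
  $\Pi$ is an $x$-stable positive system of $W_a$.  Each orbit of type $C$
  gives $\Size{W}$ triples.  On the other hand, $W_a$ is $w$-stable whenever
  $wF(a) = a$, and \eqref{eq:sum} yields
  \[
    \Size{W} N
    = \Size{C} \sum_{a \in \ft^{wF}} \sum_{z \in Z \cap W_a} \varphi_w(z)
    = \Size{C} \sum_{z \in Z} \varphi_w(z) \Size{(\ft^z)^{wF}}.
  \]
  For $z \in Z$, the map $wF$ is a Frobenius map of the vector space
  $\ft^z$, so it has $q^{\dim V^z}$ fixed points there.  Dividing by
  $\Size{W} = \Size{C}\Size{Z}$ gives the result.
\end{proof}

\end{document}
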